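# The complex approximability threshold of the independence polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal U_\Delta$ be the largest open subset of $\mathbb C$ on which no graph of maximum degree at most $\Delta$ has a zero of its independence polynomial. De Boer, Buys, Guerini, Peters and Regts conjectured that $\mathcal U_\Delta$ is connected. We prove this for every $\Delta\ge1400$, by showing that $\mathcal U_\Delta$ is a star-shaped Jordan domain. For these degrees its boundary is the exact threshold for approximation. Inside the curve there is an FPTAS, on the curve there is a randomized quasi-polynomial algorithm, and every rational point outside it is hard. For every $\Delta\ge3$ we also give an FPRAS at the Shearer threshold, which completes the classification on the real line.

## 1. Introduction

The independence polynomial of a graph $G$ is $Z_G(\lambda)=\sum_I\lambda^{|I|}$, summed over independent sets $I$. Let $\mathcal G_\Delta$ be the class of graphs of maximum degree at most $\Delta\ge3$, and let $\mathcal Z_\Delta$ be the set of zeros of their independence polynomials. Put

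$$
d=\Delta-1,\qquad \mathcal U_\Delta=\mathbb C\setminus\overline{\mathcal Z_\Delta},\qquad
\lambda^*=\frac{d^d}{(d+1)^{d+1}},\qquad \lambda_c=\lambda_c(\Delta)=\frac{d^d}{(d-1)^{d+1}}.
$$

Fix $\lambda\in\mathbb Q[i]$. The approximation problem takes an $n$-vertex graph $G\in\mathcal G_\Delta$ and $\varepsilon\in(0,1/2)$. It asks for $\widehat Z$ with $|\widehat Z-Z_G(\lambda)|\le\varepsilon|Z_G(\lambda)|$. An FPTAS solves it deterministically in time polynomial in $n/\varepsilon$. An FPRAS does so with probability at least $3/4$.

### Previous results

**Real activities.** There is an FPTAS for $-\lambda^*<\lambda<\lambda_c$ [21, 11, 15], and the problem is hard for $\lambda>\lambda_c$ [20].

Galanis, Goldberg and Štefankovič [9] proved hardness for $\lambda<-\lambda^*$ using implementations. A graph with a degree-one vertex $v$ *implements* the ratio between the total weights of the independent sets containing and avoiding $v$. They showed that below $-\lambda^*$ the implementable values are dense in $\mathbb R$.

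They left open the two critical values. Chen, Chen, Yin and Zhang [8] later settled $\lambda_c$. To my knowledge, $-\lambda^*$ has remained open.

**Complex activities.** The method of Barvinok [1] and Patel and Regts [15] gives an FPTAS on the component of $\mathcal U_\Delta$ containing $0$. Explicit subsets of that component are given in [18, 17, 4]. Bezáková, Galanis, Goldberg and Štefankovič [5] proved hardness outside the cardioid

$$
\Lambda_\Delta=\{z/(1-z)^\Delta:\ |z|\le1/d\}.
$$

However, there are zeros inside the cardioid [7, 3].

De Boer, Buys, Guerini, Peters and Regts [6] showed that #P-hard parameters are dense in $\overline{\mathcal Z_\Delta}$. They conjectured that $\mathcal U_\Delta$ is connected. This conjecture is the missing step towards an essentially complete classification; see also [16, §5.2].

Bencs, Buys and Peters [3] proved that $d\,\mathcal U_\Delta$ converges to a star-shaped set as $\Delta\to\infty$. That limit theorem does not exclude additional components for any finite $\Delta$.

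### New results

**Theorem 1.** Let $\Delta\ge1400$. There is a continuous function $r$ from the unit circle to $[\lambda^*,\lambda_c]$ such that

$$
\mathcal U_\Delta=\{s\omega:\ |\omega|=1,\ 0\le s<r(\omega)\}.
$$

In particular, $\mathcal U_\Delta$ is connected and its boundary is a Jordan curve.

**Theorem 2.** Let $\Delta\ge1400$ and $\lambda\in\mathbb Q[i]$.

- **(a)** If $\lambda\in\mathcal U_\Delta$, there is an FPTAS for $Z_G(\lambda)$ on $\mathcal G_\Delta$.
- **(b)** If $\lambda\in\partial\mathcal U_\Delta$, there is a randomized approximation algorithm with running time $\exp(O(\log^3(n/\varepsilon)))$.
- **(c)** If $\lambda\notin\overline{\mathcal U_\Delta}\cup\mathbb R_{>0}$, it is #P-hard to approximate $|Z_G(\lambda)|$ within any fixed factor, or $\arg Z_G(\lambda)$ within $\pi/4$. This holds even for bipartite $G\in\mathcal G_\Delta$.

The remaining parameters are the reals $\lambda>\lambda_c$, which are NP-hard under randomized reductions [20]. Thus, unless NP has randomized quasi-polynomial algorithms, $Z_G(\lambda)$ is approximable in randomized quasi-polynomial time **if and only if** $\lambda\in\overline{\mathcal U_\Delta}$.

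We also obtain the sharp complex version of the implementation theorem of [9].

**Theorem 3.** Let $\Delta\ge1400$ and $\lambda\in\mathbb Q[i]\setminus\mathbb R$. If $\lambda\in\overline{\mathcal U_\Delta}$, every value implemented by a graph in $\mathcal G_\Delta$ has modulus at most $35/d$. Otherwise, bipartite graphs in $\mathcal G_\Delta$ implement a dense subset of $\mathbb C$.

The last result needs no assumption that the degree is large.

**Theorem 4.** For every $\Delta\ge3$ there is an FPRAS for $Z_G(-\lambda^*)$ on $\mathcal G_\Delta$.

I do not prove the connectedness conjecture for $3\le\Delta<1400$. I also do not know whether polynomial time is possible at the non-real boundary points.

The main new tool is a maximum principle, Lemma 7. Suppose that deleting a branch of a tree never increases the modulus of its occupation ratio. If all ratios are small enough, then scaling down all activities decreases that modulus. This replaces the convexity that is available in the infinite-degree limit [3].

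## 2. Preliminaries

We use the following known results, valid for all $\Delta\ge3$.

- **(K1)** [19, 18, 17] The interval $(-\lambda^*,\lambda_c)$ lies in $\mathcal U_\Delta$. Also, $\Lambda_\Delta\cap\mathbb R=[-\lambda^*,\lambda_c]$.
- **(K2)** [6, building on 5] We have $\mathcal U_\Delta\subseteq\Lambda_\Delta$. By its definition, $\Lambda_\Delta$ lies in the disc $|\lambda|\le\lambda_c(\Delta)$.
- **(K3)** [5, Theorems 1 and 2, Proposition 6] Let $\lambda\in\mathbb Q[i]\setminus(\Lambda_\Delta\cup\mathbb R_{\ge0})$. On bipartite graphs in $\mathcal G_\Delta$, it is #P-hard to approximate $|Z_G(\lambda)|$ within a factor $1.01$, or its argument within $\pi/3$. Any output is allowed when $Z_G(\lambda)=0$. If $\lambda$ is also non-real, these graphs implement a dense subset of $\mathbb C$.
- **(K4)** [1, 15] If $\lambda\in\mathbb Q[i]$ and the segment $[0,\lambda]$ lies in $\mathcal U_\Delta$, there is an FPTAS at $\lambda$.
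- **(K5)** [8] At $\lambda_c$, Glauber dynamics mixes in polynomial time on $\mathcal G_\Delta$. By self-reducibility there is an FPRAS at $\lambda_c$.

A *$d$-tree* is a finite rooted tree, possibly empty, in which each vertex has at most $d$ children. Write $o$ for the root and $T_u$ for the subtree consisting of $u$ and its descendants. Given complex activities $\lambda_u$, define ratios from the leaves upwards by

$$
R_u=\lambda_u\prod_{w\text{ child of }u}\frac1{1+R_w}. \tag{1}
$$

Put $R_T=R_o$ and $R_\emptyset=0$. We say that $R_T$ is *defined* if no division by zero occurs. We write $R_T(\lambda)$ when all activities equal $\lambda$. By padding with empty trees, we may regard every vertex as having exactly $d$ child subtrees.

Since $\lambda^*(1-1/\Delta)^{-d}=1/\Delta$, induction gives Shearer's bound:

$$
|\lambda_u|\le\lambda^*\text{ for all }u\quad\Longrightarrow\quad |R_T|\le1/\Delta. \tag{2}
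$$

We recall the standard reduction from graphs to trees [18, 21, 2]. For a vertex $v$ of $G$, put $R_{G,v}=Z_G/Z_{G-v}-1$. This is the value implemented by $G$ when $v$ has degree one. If $v$ has neighbours $v_1,\dots,v_m$, let $G_i=G-\{v,v_1,\dots,v_{i-1}\}$. Define $T(G,v)$ recursively as the tree whose root has child subtrees $T(G_i,v_i)$. If $G\in\mathcal G_\Delta$, these child subtrees are $d$-trees of depth less than $|V(G)|$.

**Lemma 5.** Suppose $R_T(\lambda)$ is defined and $|R_T(\lambda)|\le\alpha<1/2$ for every $d$-tree $T$. Then, for all $G\in\mathcal G_\Delta$ and $v\in V(G)$,

$$
Z_G(\lambda)\ne0,\qquad R_{G,v}(\lambda)=R_{T(G,v)}(\lambda),\qquad |R_{G,v}(\lambda)|\le\frac{\alpha}{1-\alpha}.
$$

*Proof.* Induct on $|V(G)|$. Telescoping gives

$$
R_{G,v}=\lambda\frac{Z_{G-\{v,v_1,\dots,v_m\}}}{Z_{G-v}}
=\lambda\prod_{i=1}^m\frac{Z_{G_i-v_i}}{Z_{G_i}}
=\lambda\prod_{i=1}^m\frac1{1+R_{G_i,v_i}}.
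$$

This equals $R_{T(G,v)}$. Omitting at most one factor leaves the ratio of a $d$-tree, so $|R_{G,v}|\le\alpha/(1-\alpha)<1$. Hence $Z_G=(1+R_{G,v})Z_{G-v}\ne0$. ∎

Under the same hypothesis, deleting the vertices $1,\dots,n$ of $G$ one at a time gives

$$
Z_G=\prod_{j=1}^n\bigl(1+R_{G[\{1,\dots,j\}],\,j}\bigr). \tag{3}
$$

Except in Section 6, assume from now on that $d\ge1399$. Define

$$
\mathcal B=\{\lambda:\ R_T(\lambda)\text{ is defined and }|R_T(\lambda)|\le35/d\text{ for every }d\text{-tree }T\}.
$$

The set $\mathcal B$ is closed, by continuity of (1) and induction on the size of $T$. We will show that it agrees with $\overline{\mathcal U_\Delta}$ off the real axis.

## 3. One large ratio forces zeros and hardness

We spend most of the degree on boosting the activity, then apply known results with a smaller degree bound. Decorations of this kind are used in [9] and [3].

**Lemma 6.** Let $\lambda\notin\mathcal B\cup\mathbb R$. Then $\lambda\in\overline{\mathcal Z_\Delta}$. If also $\lambda\in\mathbb Q[i]$, then the hardness conclusions of Theorem 2(c) hold, and bipartite graphs in $\mathcal G_\Delta$ implement a dense subset of $\mathbb C$.

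*Proof.* Take a smallest $d$-tree $T$ violating the condition defining $\mathcal B$. Its child subtrees $T_1,\dots,T_d$ satisfy the condition. Hence $R_T$ is defined and $|R_T|>35/d$.

Choose $S$ among the $T_i$ so that $x=1/(1+R_S(\lambda))$ has the largest modulus. Then $|\lambda||x|^d>35/d$. By (2),

$$
|\lambda|>\lambda^*>\frac1{e(d+1)}>\frac1{96}\cdot\frac{35}d.
$$

The interval $[0.22d,\,0.222d]$ contains two consecutive integers. For at least one of them, say $k$, the number $\mu=\lambda x^{d-k}$ is non-real. Otherwise $x$, and then $\lambda$, would be real. We have

$$
|\mu|=\bigl(|\lambda||x|^d\bigr)^{1-k/d}|\lambda|^{k/d}>\frac{35}d\,96^{-0.222}>\frac{12.6}d.
$$

On the other hand $k\ge308$, so

$$
\lambda_c(k+1)=\frac1k\Bigl(\frac{k}{k-1}\Bigr)^{k+1}\le\frac{e^{(k+1)/(k-1)}}k<\frac{2.74}k<\frac{12.5}d.
$$

Therefore $\mu\notin\Lambda_{k+1}\cup\mathbb R$.

Given $H\in\mathcal G_{k+1}$, form $H'$ by joining each vertex of $H$ to the roots of $d-k$ private copies of $S$. If $S$ is empty, let $H'=H$. Then $H'\in\mathcal G_\Delta$, and $H'$ is bipartite if $H$ is. Moreover, $Z_S(\lambda)=\prod_{u\in S}(1+R_u)\ne0$. Summing over the attached trees gives, for $z$ near $\lambda$,

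$$
Z_{H'}(z)=Z_S(z)^{(d-k)|V(H)|}\,Z_H(\phi(z)),\qquad \phi(z)=\frac{z}{(1+R_S(z))^{d-k}}. \tag{4}
$$

Here $\phi(\lambda)=\mu$.

*Zeros.* The rational function $\phi$ is nonconstant, since $\phi'(0)=1$. It therefore maps every neighbourhood of $\lambda$ onto a neighbourhood of $\mu$. By (K2), $\mu\in\overline{\mathcal Z_{k+1}}$. Now (4) gives $\lambda\in\overline{\mathcal Z_\Delta}$.

*Hardness.* If $\lambda\in\mathbb Q[i]$, then $\mu\in\mathbb Q[i]$, and the nonzero prefactor in (4) is computable in polynomial time. Apply (K3) with degree bound $k+1$. This gives hardness at $\lambda$ for the modulus within a factor $1.001$, and for the argument within $\pi/4$. Taking disjoint copies of the input extends the first statement to any fixed factor.

*Density.* Suppose $H$ implements $\rho\ne-1$ at activity $\mu$, with terminal $v$. Then $R_{H',v}(\lambda)=\rho$, and $v$ has degree at most $1+d-k<\Delta$ in $H'$. A new pendant vertex attached to $v$ implements $\lambda/(1+\rho)$. By (K3), these values are dense. ∎

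## 4. A maximum principle for pruned trees

Put $a=36/d$. Consider a nonempty $d$-tree with nonzero activities and with $|R_u|\le a$ at every vertex. All its ratios are nonzero. Define

$$
p_u=\frac{R_u}{1+R_u},\qquad \kappa_u=\frac{\lambda_u}{R_o}\frac{\partial R_o}{\partial\lambda_u}.
$$

By (1) and the chain rule,

$$
\kappa_o=1,\qquad \kappa_w=-p_w\kappa_u\quad\text{for each child }w\text{ of }u. \tag{5}
$$

Since $d\ge1399$, every vertex $u$ satisfies

$$
\sum_{w\text{ child of }u}|p_w|^2\le d\Bigl(\frac{36}{d-36}\Bigr)^2<0.98. \tag{6}
$$

Let $R^{(u)}$ be the ratio of the pruned tree $T-T_u$. In particular, $R^{(o)}=0$.

**Lemma 7.** Suppose that, for every $u$, the ratio $R^{(u)}$ is defined and $|R^{(u)}|\le|R_o|$. Then

$$
\operatorname{Re}\sum_u\kappa_u\ \ge\ \frac1{100}\sum_u|\operatorname{Re}\kappa_u|.
$$

*Proof.* Let $u\ne o$ have parent $v$. Let $\rho(z)$ be the root ratio after multiplying $\lambda_u$ by $z$.

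By (1), $\rho$ is the composition of $z\mapsto zR_u$ with maps of the form $y\mapsto\mu/(1+y)$, where $\mu\ne0$. So $\rho$ is a Möbius transformation. Setting $z=0$ makes the ratio at $u$ zero, and setting $z=\infty$ makes the ratio at $v$ zero. Thus

$$
\rho(1)=R_o,\qquad\rho'(1)=\kappa_uR_o,\qquad\rho(0)=R^{(u)},\qquad\rho(\infty)=R^{(v)}.
$$

Injectivity of $\rho$ gives $R^{(u)}\ne R_o$. For every vertex we may therefore define

$$
b_u=\frac{R_o}{R_o-R^{(u)}},\qquad y_u=\operatorname{Re}b_u.
$$

The hypothesis $|R^{(u)}/R_o|\le1$ implies $y_u\ge1/2>0$.

The Möbius transformation $R_o/(R_o-\rho(z))$ has its pole at $1$, with residue $-1/\kappa_u$. Its value at infinity is $b_v$. Hence

$$
\frac{R_o}{R_o-\rho(z)}=b_v+\frac1{\kappa_u(1-z)}.
$$

At $z=0$ this reads $1/\kappa_u=b_u-b_v$. Taking real parts gives the key identity

$$
\operatorname{Re}\kappa_u=|\kappa_u|^2\,(y_u-y_v). \tag{7}
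$$

Since $b_o=\kappa_o=1$, this also holds for $u=o$ if we read $y_v=0$ there.

Put $E=\sum_u|\kappa_u|^2y_u$. Sum (7) over $u$, collect the coefficient of each $y_u$, and apply (5) and (6):

$$
\operatorname{Re}\sum_u\kappa_u=\sum_u|\kappa_u|^2y_u\Bigl(1-\sum_{w\text{ child of }u}|p_w|^2\Bigr)\ge0.02\,E.
$$

Using $|y_u-y_v|\le y_u+y_v$ in (7) gives, in the same way, $\sum_u|\operatorname{Re}\kappa_u|\le1.98\,E$. The two inequalities prove the lemma. ∎

For non-real activities, the real parts of the $\kappa_u$ control their moduli.

**Lemma 8.** For every compact $L\subset\mathbb C\setminus\mathbb R$ there is $\gamma=\gamma(L,d)>0$ with the following property. Every $d$-tree with activities in $L$ and all $|R_u|\le a$ satisfies

$$
\sum_u|\operatorname{Re}\kappa_u|\ge\gamma\sum_u|\kappa_u|.
$$

*Proof.* Let $u\ne o$ have parent $v$, and put $\omega=\kappa_u/|\kappa_u|$. With $w$ ranging over the children of $u$, equation (5) gives

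$$
\frac{|\operatorname{Re}\kappa_u|+|\operatorname{Re}\kappa_v|+\sum_w|\operatorname{Re}\kappa_w|}{|\kappa_u|}
=|\operatorname{Re}\omega|+\bigl|\operatorname{Re}\bigl(\omega(1+1/R_u)\bigr)\bigr|+\sum_w|\operatorname{Re}(\omega p_w)|.
$$

By (1), the right side is a continuous function of $\omega$, of $\lambda_u$, and of the $d$ child ratios, padded with zeros. These variables range over the compact set $|\omega|=1$, $\lambda_u\in L$, $|R_w|\le a$.

If this function vanished, then $\omega=\pm i$, and $R_u$ and all the $R_w$ would be real. Then $\lambda_u=R_u\prod_w(1+R_w)$ would be real, a contradiction. So the function is at least some $\gamma_0\in(0,1]$.

At the root, $|\operatorname{Re}\kappa_o|=|\kappa_o|$. Multiply by $|\kappa_u|$ and sum over all $u$. Each vertex is counted at most $d+2$ times, so $\gamma=\gamma_0/(d+2)$ works. ∎

**Proposition 9.** Let $\lambda\in\mathcal B\setminus\mathbb R$. There is a rational $\eta\in(0,1/2)$ with the following property. If $t\in[0,1]$ and the activities of a $d$-tree $T$ satisfy

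$$
|\lambda_u/\lambda-t|\le\eta(1-t)\quad\text{for all }u,
$$

then $R_T$ is defined and $|R_T|<a$.

*Proof.* Choose $t_0\in(0,1)$ with $2t_0|\lambda|\le\lambda^*$. Choose $\eta_0\in(0,t_0/2]$ so small that

$$
L=\{\lambda(t+\zeta):\ t_0\le t\le1,\ |\zeta|\le\eta_0\}
$$

avoids $\mathbb R$. Take $\gamma$ from Lemma 8. Choose a positive rational $\eta\le\eta_0$ with $2\eta/t_0<\gamma/100$. For $t\le t_0$, the claim follows from (2).

Now fix $T$ and numbers $\zeta_u$ with $|\zeta_u|\le\eta$. It suffices to prove the bound along the path

$$
\lambda_u(t)=\lambda\bigl(t+(1-t)\zeta_u\bigr),\qquad t_0\le t\le1.
$$

These activities lie in $L$, and

$$
\Bigl|\frac{t\lambda_u'(t)}{\lambda_u(t)}-1\Bigr|=\frac{|\zeta_u|}{|t+(1-t)\zeta_u|}\le\frac{2\eta}{t_0}. \tag{8}
$$

Let $\mathcal F$ consist of the empty tree and all connected subgraphs of $T$, each rooted at its vertex nearest $o$. This finite family is closed under $S\mapsto S_u$ and $S\mapsto S-S_u$. At $t=1$, all its ratios have modulus at most $35/d<a$. Wherever they all have modulus at most $a$, they remain defined and smooth for nearby $t$.

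Suppose the claim fails. Decreasing $t$ from $1$, we reach a first value $t_1\in[t_0,1)$ at which $\max_{S\in\mathcal F}|R_S|=a$. The maximum is less than $a$ on $(t_1,1]$.

Let $S$ attain the maximum at $t_1$. By the closure properties of $\mathcal F$, Lemmas 7 and 8 apply to $S$. Together with (8), they give, at $t=t_1$,

$$
t\,\frac{\mathrm d}{\mathrm dt}\log|R_S|
=\operatorname{Re}\sum_{u\in S}\kappa_u\frac{t\lambda_u'(t)}{\lambda_u(t)}
\ge\Bigl(\frac\gamma{100}-\frac{2\eta}{t_0}\Bigr)\sum_{u\in S}|\kappa_u|>0.
$$

So $|R_S|>a$ for $t$ slightly larger than $t_1$. This is a contradiction. ∎

## 5. Proofs of Theorems 1, 2(a), 2(c) and 3

Write $\mathcal U=\mathcal U_\Delta$. Lemma 6 gives $\mathcal U\setminus\mathbb R\subseteq\mathcal B$. Since $\mathcal U$ is open and $\mathcal B$ is closed, $\overline{\mathcal U}\subseteq\mathcal B$.

Conversely, let $\lambda\in\mathcal B\setminus\mathbb R$ and $0\le t<1$. By Proposition 9 and Lemma 5, the disc of radius $\eta(1-t)|\lambda|$ about $t\lambda$ misses $\mathcal Z_\Delta$. Thus $t\lambda\in\mathcal U$. Letting $t\to1$ yields

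$$
\mathcal B\setminus\mathbb R=\overline{\mathcal U}\setminus\mathbb R. \tag{9}
$$

On the real axis, (K1) and (K2) give $\overline{\mathcal U}\cap\mathbb R=[-\lambda^*,\lambda_c]$, and the open interval lies in $\mathcal U$. Combining the real and non-real cases,

$$
t\,\overline{\mathcal U}\subseteq\mathcal U\qquad\text{for all }0\le t<1. \tag{10}
$$

For $|\omega|=1$, put $r(\omega)=\sup\{s:s\omega\in\mathcal U\}$. By (2), Lemma 5 and (K2), we have $\lambda^*\le r(\omega)\le\lambda_c$. From (10) and the openness of $\mathcal U$,

$$
\mathcal U=\{s\omega:0\le s<r(\omega)\},\qquad \overline{\mathcal U}=\{s\omega:0\le s\le r(\omega)\}.
$$

The first set is open, so $r$ is lower semicontinuous. The second is closed, so $r$ is upper semicontinuous. This proves Theorem 1.

Theorem 2(a) now follows from (K4). Theorem 2(c) follows from (9) and Lemma 6 for non-real $\lambda$, and from (K3) for $\lambda<-\lambda^*$.

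For Theorem 3, density outside $\overline{\mathcal U}$ follows from (9) and Lemma 6. If $v$ has degree one, then $T(G,v)$ is a $d$-tree. So the bound on $\overline{\mathcal U}$ follows from $\overline{\mathcal U}\subseteq\mathcal B$ and Lemma 5. ∎

## 6. The Shearer threshold: proof of Theorem 4

In this section $\Delta\ge3$ is arbitrary. We express each tree ratio as a probability in a critical branching process. The construction is a Bernoulli factory in the sense of [12]. It is related to the branching process used to count witness trees in [14].

For a $d$-tree $T$, put $q_T=-\Delta R_T(-\lambda^*)$. Let $X$ have the geometric distribution $\Pr[X=m]=(1-1/\Delta)\Delta^{-m}$ for $m\ge0$. Its mean is $1/d$.

If $T$ has child subtrees $T_1,\dots,T_d$, then (1) and the identity $\Delta\lambda^*=(1-1/\Delta)^d$ give

$$
q_T=\prod_{i=1}^d\frac{1-1/\Delta}{1-q_{T_i}/\Delta}=\prod_{i=1}^d\mathbb E\bigl[q_{T_i}^{X}\bigr]. \tag{11}
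$$

Define a procedure $\mathrm{Coin}(T)$ as follows.

1. If $T$ is empty, return $0$.
2. Draw independent copies $X_1,\dots,X_d$ of $X$.
3. For each $i$, make $X_i$ independent calls to $\mathrm{Coin}(T_i)$.
4. Return the product of the results. The empty product is $1$.

By (11) and induction, the output is $1$ with probability $q_T$. Each call makes at most $d\cdot\mathbb E X=1$ direct recursive calls in expectation. Hence the expected number of calls at each recursion depth is at most $1$. If $T$ has depth less than $n$, the expected total is at most $n+1$.

A tree $T(H,v)$ need not be built. A call only stores the current induced subgraph and its distinguished vertex, and takes expected polynomial time apart from its recursive calls.

Each factor of (3) has the form

$$
1-\lambda^*\prod_{i=1}^{\Delta}(1-q_i/\Delta)^{-1},
$$

where each $q_i$ is the bias of such a coin. For all $(q_i)\in[0,1]^\Delta$, the subtracted term is at most $1/d\le1/2$. So the factor lies in $[1/2,1]$. The absolute values of its partial derivatives sum to at most $\Delta/d^2<1$. Its logarithm is therefore $2$-Lipschitz in the maximum norm.

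It suffices to estimate the at most $n\Delta$ biases to within $\varepsilon/(4n)$. By Hoeffding's inequality, $O(n^2\varepsilon^{-2}\log(n\Delta))$ tosses of each coin achieve this simultaneously with probability at least $7/8$.

The expected running time is polynomial in $n$, $\Delta$ and $1/\varepsilon$. Stopping after eight times that polynomial bound leaves a success probability of at least $3/4$. ∎

## 7. The boundary curve: proof of Theorem 2(b)

The two real boundary points are covered by Theorem 4 and (K5). So let $\lambda\in\mathbb Q[i]\cap(\mathcal B\setminus\mathbb R)$, and take $\eta$ from Proposition 9. Constants may depend on $\lambda$ and $\Delta$. Put $N=\lceil Cn/\varepsilon\rceil$ for a sufficiently large constant $C$.

We move from $0$ towards $\lambda$ in $O(\log N)$ steps of analytic continuation. Between steps, we restore precision by Newton's method, solving the linear systems by sampling. Recursive linearization combined with sampling appears in a different setting in [10]. The estimator below is a variant of Knuth's [13].

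### Step 1: reduction to trees

Let $0<t\le1$. By Proposition 9 and Lemma 5, $|R_{G,v}(t\lambda)|\le a/(1-a)<1/2$. Therefore

$$
\Bigl|t\frac{\mathrm d}{\mathrm dt}\log Z_G(t\lambda)\Bigr|=\Bigl|\sum_v\frac{R_{G,v}(t\lambda)}{1+R_{G,v}(t\lambda)}\Bigr|\le n.
$$

Put $t_*=1-1/N$. Replacing $\lambda$ by $t_*\lambda$ changes $\log Z_G$ by $O(n/N)$.

By (3), it now suffices to estimate at most $n\Delta$ ratios $R_T(t_*\lambda)$, each within $1/N$ and with failure probability at most $e^{-N}$. The resulting error in $\log Z_G$ is again $O(n/N)$. Each $T$ is a $d$-tree of depth less than $N$. Its vertices have names of polynomial length, and their children can be listed in polynomial time.

Fix such a tree $T$. A *table* is a complex vector indexed by its vertices. Tables may be exponentially long, and we will compute only the entries that are requested. We use the maximum norm for tables and the induced norm for matrices, which is the largest absolute row sum.

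Let $\mathbf R(t)$ be the table of ratios $R_u$ at activity $t\lambda$. It is the fixed point of

$$
F_t(z)_u=t\lambda\prod_{w\text{ child of }u}(1+z_w)^{-1}.
$$

### Step 2: improving precision

**Lemma 10.** Let $t\in[0,1-1/(2N)]$ be rational, with bit length polynomial in $N$. Suppose we can query a table $z$ with $\|z-\mathbf R(t)\|\le\delta\le N^{-4}$. Then any entry of $\mathbf R(t)$ can be estimated within $\delta^{3/2}$, with failure probability at most $e^{-N^2}$, using $\delta^{-O(1)}$ queries and time.

*Proof.* Let $J(z)$ be the Jacobian of $F_t$. Its only nonzero entries go from a parent to a child, so it is nilpotent. Put $\Gamma(z)=(I-J(z))^{-1}$. The entry $\Gamma(z)_{uv}$ is the product of the entries of $J(z)$ along the downward path from $u$ to $v$. It is zero if there is no such path.

*Conditioning.* By Proposition 9, $R_u$ is holomorphic in the activities and bounded by $1$ on the polydisc of radius $\eta(1-t)|\lambda|$ about the constant vector $t\lambda$. Apply Cauchy's estimate along a direction whose coordinates have modulus one, with phases chosen to align the partial derivatives. This gives

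$$
\sum_v|\partial R_u/\partial\lambda_v|=O(N).
$$

Also,

$$
\frac{\partial R_u}{\partial\lambda_v}=\Gamma(\mathbf R(t))_{uv}\prod_{w\text{ child of }v}(1+R_w)^{-1},
$$

and the product has modulus at least $2^{-d}$. Thus $\|\Gamma(\mathbf R(t))\|=O(N)$. Since $\|J(z)-J(\mathbf R(t))\|=O(\delta)$, a Neumann series gives $\|\Gamma(z)\|\le M$ for a fixed $M=O(N)$.

*The Newton step.* Let $h=F_t(z)-z$. Then $\|h\|=O(\delta)$, so $\|h\|\le1$. Taylor's theorem gives

$$
\mathbf R(t)-z=h+J(z)(\mathbf R(t)-z)+O(\delta^2).
$$

Hence, for large $N$,

$$
\|\mathbf R(t)-z-\Gamma(z)h\|=O(N\delta^2)\le\delta^{3/2}/2.
$$

It remains to estimate $(\Gamma(z)h)_u$ within $\delta^{3/2}/2$.

*Sampling.* For $v\in T_u$, put $g_v=\Gamma(z)_{uv}$. The path-product formula gives

$$
\sum_{w\in T_v}|g_w|\le M|g_v|. \tag{12}
$$

Discard the vertices with $g_v=0$. Let $q_v$ be the largest integer power of $2$ not exceeding the minimum of $|g|$ on the path from $u$ to $v$. Then $q_u=1$, and $q$ is nonincreasing down the tree. Applying (12) at the minimizing vertex gives

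$$
q_v\le|g_v|\le2Mq_v.
$$

Grow a random subtree $A$ from $u$. Whenever $v\in A$, include each child $w$ independently with probability $q_w/q_v$. Then $\Pr[v\in A]=q_v$, so $\mathbb E|A|\le M$. The variable

$$
Y=\sum_{v\in A}g_vh_v/q_v
$$

has mean $(\Gamma(z)h)_u$, and computing it takes $O(|A|)$ queries.

If $v$ is the lowest common ancestor of $w$ and $w'$, then $\Pr[w,w'\in A]=q_wq_{w'}/q_v$. Therefore

$$
\mathbb E|Y|^2\le\sum_v\frac1{q_v}\Bigl(\sum_{w\in T_v}|g_w|\Bigr)^2\le2M^3\sum_v|g_v|\le2M^4.
$$

Average $O(M^4\delta^{-3})$ independent copies of $Y$, returning $0$ if more than a suitable $O(M^5\delta^{-3})$ vertices are visited. By the inequalities of Chebyshev and Markov, the result is within $\delta^{3/2}/8$ of the mean with probability at least $3/4$.

Take the medians of the real and imaginary parts over $O(N^2)$ repetitions. Add $z_u$ and round to $O(\log(1/\delta))$ bits. This gives the required accuracy and failure probability. As $N\le\delta^{-1/4}$, the cost is $\delta^{-O(1)}$. ∎

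Applying the lemma at every vertex defines a new table. Iterate with $\delta_0=N^{-4}$ and $\delta_{j+1}=\delta_j^{3/2}$. The costs multiply, while $\log(1/\delta_j)$ grows geometrically. Thus a table of accuracy $N^{-4}$ yields a table of any accuracy $\delta\le N^{-4}$. Each new entry costs $\delta^{-O(1)}$ time and queries to the original table.

### Step 3: continuation

Suppose $0\le t<t_*$ and we have a table $z$ with $\|z-\mathbf R(t)\|\le N^{-4}/2$. Put

$$
\sigma=\eta(1-t),\qquad t'=\min\{t+\sigma/2,\ t_*\}.
$$

We construct an equally accurate table at $t'$.

For a vertex $u$, the function $f(s)=\mathbf R(t+\sigma s)_u$ is holomorphic near the closed unit disc and bounded there by $1$, by Proposition 9. Let $m=\lceil12\ln N\rceil$, and take the nodes $s_j=jN^{-6}$ for $0\le j<m$.

Schwarz's lemma gives $|f(s_j)-f(0)|\le2N^{-5}$. So $z$ has accuracy $N^{-4}$ at each parameter $t+\sigma s_j$. These parameters are at most $1-1/(2N)$. By Step 2, we can obtain every $f(s_j)$ within $N^{-6m-6}$, at cost $\exp(O(\log^2N))$.

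Let $P$ be the polynomial of degree less than $m$ interpolating $f$ at the nodes. For $0\le s\le1/2$, Hermite's remainder formula gives

$$
|f(s)-P(s)|=\Bigl|\frac1{2\pi i}\oint_{|\xi|=1}\frac{f(\xi)}{\xi-s}\prod_j\frac{s-s_j}{\xi-s_j}\,\mathrm d\xi\Bigr|\le2(2/3)^m\le N^{-4}/8.
$$

Each Lagrange coefficient at such an $s$ has modulus at most $N^{6m}$. The errors at the nodes therefore contribute at most $mN^{-6}\le N^{-5}$.

Evaluate at $s=(t'-t)/\sigma$ and round to $O(\log N)$ bits. This gives $\mathbf R(t')_u$ within $N^{-4}/2$, using $\exp(O(\log^2N))$ time and queries to $z$.

### Step 4: the whole algorithm

Start from the exact table $\mathbf R(0)=0$. Every continuation step except the last multiplies $1-t$ by $1-\eta/2$. So we reach $t_*$ in $O(\log N)$ steps.

For the error analysis, regard all entries of all intermediate tables as defined in advance, each with its own random bits. There are at most $N$ tables, each with at most $\Delta^{N}$ entries. If all earlier tables are accurate, a given entry fails with probability at most $e^{-N^2}$. Hence the probability of any failure is at most $N\Delta^Ne^{-N^2}\le e^{-N}$.

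The algorithm computes entries only on request and stores them, so repeated requests get the same answer. This produces the same output distribution. Computing the root entry of the last table takes time

$$
\exp(O(\log^2N))^{O(\log N)}=\exp(O(\log^3N)).
$$

Together with Step 1, this proves Theorem 2(b). ∎

## 8. The degree restriction

The assumption $\Delta\ge1400$ makes two estimates meet. Lemma 6 bounds ratios by $O(1/d)$ on every zero-free component, while the maximum principle needs a bound of about $1/\sqrt d$. A sharper form of Lemma 6 would lower the threshold.

For $\Delta\le5$ a further idea is needed. In those cases the sum in (6) already exceeds $1$ for a vertex with $d$ leaf children when $\lambda$ is near $\lambda_c$.
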